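\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\E{\mathbb E}
\def\range{\mathcal I^u_N}\def\mix{t_{\mathrm{mix}}}\def\B{\mathrm B}
\def\En{\mathcal E}\def\D{\mathcal D}\def\cc{\mathfrak c}\def\NN{\mathbf N}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Mixing time on a sparse random walk range]{Sharp asymptotics for the mixing time on a sparse random walk range in three dimensions}
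\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\range$ be the graph induced by the first $uN^3$ steps of a simple random walk on the three-dimensional torus of side $N$. We show that its mixing time is asymptotic to a constant times $N^2u^{-\beta}$ whenever $u\to0$ and $uN\to\infty$. We also show that the effective conductivity of random interlacements on $\Z^3$ is asymptotic to a constant times $u^{1+\beta}$ as $u\to0$. Here $\beta\in(1,5/3]$ is the resistance exponent of a random walk path, whose existence is part of the result.
\end{abstract}

\maketitle

\section{Introduction}

Run a simple random walk on $(\Z/N\Z)^3$ for $\lfloor uN^3\rfloor$ steps from a uniform starting point, and let $\range$ be the subgraph induced by the visited vertices. We determine how the mixing time of this graph depends on $u$ when $u$ is small.

The lazy walk on a finite connected graph stays put with probability $\frac12$ and otherwise moves to a uniformly chosen neighbor. Writing $p_k$ for its transition probabilities and $\pi$ for its stationary law, we set
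\[
\mix=\min\Big\{k:\ \max_{x,y}\big|p_k(x,y)/\pi(y)-1\big|\le\tfrac14\Big\}.
\]

\begin{theorem}\label{thm:mix}
There are $\beta\in(1,\frac53]$ and $\kappa_1\in(0,\infty)$ such that, if $u=u_N\to0$ and $uN\to\infty$, then
\[
\frac{\mix(\range)}{N^2u^{-\beta}}\longrightarrow\kappa_1\qquad\text{in probability.}
\]
\end{theorem}

This covers all walks whose length is much larger than $N^2$ and much smaller than $N^3$. There is a counterpart for the random interlacements $\mathcal I^u\subset\Z^3$ of \cite{Sz1}. Their effective conductivity is
\[
\Sigma(u)=\inf_\chi\ \E\Big[\sum_{i=1}^3 1_{\{0,e_i\in\mathcal I^u\}}\big(1_{\{i=1\}}+\chi(\mathcal I^u-e_i)-\chi(\mathcal I^u)\big)^2\Big],
\]
where $\chi$ ranges over bounded measurable functions.

\begin{theorem}\label{thm:cond}
With the same $\beta$, there is $\kappa_2\in(0,\infty)$ such that $\Sigma(u)\sim\kappa_2u^{1+\beta}$ as $u\to0$.
\end{theorem}

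For fixed $u$ and $d\ge3$, Procaccia and Shellef \cite{PS} bounded the mixing time by $N^2$ times an iterated logarithm, and \v Cern\'y and Sapozhnikov \cite{CS} proved that it has order $N^2$. These results do not control the dependence on $u$. Transport on sparse random walk ranges was proposed in \cite{BHK} as a model for rocks of low porosity. The chemical distance on low-intensity interlacements has been studied for $d\ge5$ in \cite{HPR,HLPS}, and the case $d=3$ is listed as open in \cite{HLPS}.

The obstacle in three dimensions is already present for a single path. For $d\ge4$ the range of a walk is a line on large scales \cite{Cr,CrS}, whereas for $d=3$ it has loops on every scale. Burdzy and Lawler \cite{BL} bounded the growth of its resistance. B\"aumler and Hutchcroft \cite{BH} and Shiraishi \cite{Sh} obtained exponents for graphs built from pieces of a Brownian path, leaving open the extension to the walk.

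Our main ingredient is therefore a statement about the simple random walk $S$ on $\Z^3$. We identify sets of vertices with the graphs they induce, write $R_G$ for effective resistance in $G$, and omit integer parts. Let $W$ be Brownian motion with covariance $\frac13\mathrm{Id}$, and let $a_n=\E R_{S[0,n]}(S_0,S_n)$.

\begin{theorem}\label{thm:res}
\begin{enumerate}[(a)]
\item There are $\beta\in(1,\frac53]$ and $\kappa_0\in(0,\infty)$ such that $a_n\sim\kappa_0n^{\beta/2}$.
\item Let $A\subset(0,\infty)$ be a finite union of compact intervals and $s,t\in A$. There is a measurable functional $\mathcal R$ such that
\[
\big(n^{-1/2}S_{n\,\cdot}\,,\ a_n^{-1}R_{S(nA)}(S_{ns},S_{nt})\big)\longrightarrow\big(W,\mathcal R(W)\big)\quad\text{in law.}
\]
The value $\infty$ is allowed and is treated as an isolated point. The limit is unchanged if $s$, $t$ and the endpoints of $A$ are moved by $O(1/n)$.
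\end{enumerate}
\end{theorem}

Section~\ref{sec:pre} introduces \emph{beads}, which are pieces of the Brownian path attached to the rest only at their two ends. In Section~\ref{sec:sep} we show that finitely many beads of any prescribed kind cut the path across an annulus. This uses Lupu's isomorphism \cite{Lu} and two comparisons in the spirit of Aizenman and Grimmett \cite{AG}. In Section~\ref{sec:res} we deduce that almost all the energy of a current is dissipated in such beads, which lets us compare two walks coupled to one Brownian motion. This step is inspired by the uniqueness proofs in \cite{GM,MY} and by Kozma's comparison of lattices \cite{Ko}. Section~\ref{sec:hom} proves homogenization uniformly in $u$, using the Neumann cell problem as in \cite{AKM}. Section~\ref{sec:end} completes the proofs.

Constants $c,C$ may change from line to line and depend only on parameters already fixed.

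\section{Preliminaries}\label{sec:pre}

We write $\B(x,r)$ for Euclidean balls. Testing the capacity with the occupation measure gives
\begin{equation}\label{eq:cap}
\P\big[\capa S[0,k]\le\eta\sqrt k\big]\le C\eta .
\end{equation}
A walk or Brownian motion started in $\B(x,2r)$ hits $F\subset\B(x,r)$ before leaving $\B(x,4r)$ with probability at least $c\capa(F)/r$. For this, the Harnack inequality, the local limit theorem and strong approximation, see \cite{LL}.

Lawler \cite{La1,La3} proved that there is $\zeta\in(0,\frac12)$ such that two independent Brownian motions started at distance $1$ satisfy
\begin{equation}\label{eq:zeta}
ct^{-\zeta}\le\P\big[W[0,t]\cap W'[0,t]=\emptyset\big]\le Ct^{-\zeta},\qquad t\ge1 .
\end{equation}

\subsection{Resistance along a path}
Let $M_n=\max_{i\le j\le n}R_{S[i,j]}(S_i,S_j)$ and $b_n=\E M_n$.

\begin{lemma}\label{l:tail}
The sequence $b_n$ is nondecreasing and subadditive, $\P[M_n\ge5kb_n]\le4^{-k}$ for $k\in\mathbb N$, and $b_n\ge a_n\ge c\sqrt n$.
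\end{lemma}

\begin{proof}
By the triangle inequality and Rayleigh monotonicity, $M$ is subadditive under concatenation of paths. Restart the walk whenever $M$ reaches $4b_n$. At that moment $M\le5b_n$, and each stage ends within $n$ steps with probability at most $\frac14$. This gives the tail bound.

By \eqref{eq:cap}, the $1$-neighborhood of $S[0,2n]$ has expected capacity at least $c\sqrt n$. This capacity is a sum of escape probabilities from points $S_i+v$ with $|v|_1=2$. Hence, for some such $v$, the ranges of independent $n$-step walks from $0$ and $v$ are at $\ell^1$-distance at least $2$ with probability at least $cn^{-1/2}$. The same bound follows for $S[0,i]$ and $S[i+2,n]$. For each $i$ where this happens, the edges from $S_{i+1}$ to $S[i+2,n]$ form a cutset of size at most $6$. These cutsets are disjoint, so the Nash-Williams inequality gives $a_n\ge c\sqrt n$.
\end{proof}

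\subsection{Coupling with Brownian motion}
The following Beurling-type estimate is of a standard kind, cf.~\cite{La2}.

\begin{lemma}\label{l:near}
There is $q\ge2$ such that the following holds for $Y=W$, and for $Y=n^{-1/2}S_{n\,\cdot}$ with $n\ge h^{-4q}$. With probability at least $1-C(T)h$, whenever $s,t\le T$ and $|Y_s-Y_t|\le h^q$, the sets $Y[s-h,s+h]$ and $Y[t-h,t+h]$ intersect.
\end{lemma}

\begin{proof}
Fix a time $s'$ and a dyadic $r\in[4h^q,h]$. Follow $Y$ from its first exit of $\B(Y_{s'},r)$ after $s'$ until it has moved a further distance $r/2$. Call $r$ fat if this piece has capacity at least $\eta r$. Given the pieces at smaller radii, this has probability close to $1$ when $\eta$ is small. So we can fix $\eta$, independently of $q$, such that with probability $1-Ch$ half of the radii are fat for every $s'\in h^{3q}\Z\cap[0,T+1]$. We may also assume that $Y$ moves less than $h^q$ in every time interval of length $h^{3q}$, and more than $20h$ in every one of length $h/8$.

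A new path started within $h^q$ of $Y_s$ then has chance $c\eta$ to hit $Y[s,s+h/4]$ at every third fat radius. If $q$ is large, it does so before moving $10h$, except with probability $h^3$. Split $[0,T]$ into intervals of length $h/4$. For nonadjacent intervals $I<I'$, apply the strong Markov property at the first time in $I'$ when $Y$ is within $h^q$ of $Y(I)$. Now sum over the $Ch^{-2}$ pairs.
\end{proof}

We need a coupling that is local and stationary in time. Cut $[0,\infty)$ into \emph{cells} by an independent Poisson process of rate $n^{1/4}$. On a cell of length $t$, sample $\lfloor nt\rfloor$ steps of a walk from the increments of $W$ on that cell by the Koml\'os--Major--Tusn\'ady coupling, independently for different cells. The concatenation is a simple random walk independent of the cells. Let $X_t$ be its position at Brownian time $t$, divided by $\sqrt n$.

Let $\delta$ be small and $n\ge\delta^{-6q}$. Call times $s,t$ \emph{close} if $|W_s-W_t|\le\delta^{1.1q}$. With probability at least $1-C(T)\delta$, the following hold on $[0,T]$.
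\begin{enumerate}
\item[(C1)] We have $|X_t-W_t|\le n^{-1/5}$, cells are shorter than $\delta$, and the number of steps up to time $t$ is $nt+O(n^{1/3})$. On intervals of length $2\delta$, $W$ oscillates by at most $\delta^{2/5}$. In particular, $s,t$ are close if $X_s,X_t$ are equal or adjacent.
\item[(C2)] If $s,t$ are close, their $\delta$-neighborhoods have intersecting images under $W$, and also under $X$.
\item[(C3)] No vertex is visited at four times with mutual distances at least $\delta$.
\end{enumerate}
Here (C2) follows from Lemma~\ref{l:near}, and (C3) fails with probability at most $Cn(\delta n)^{-3/2}$.

Give every edge the same resistance, to be specified when it matters. Put $R_A(s,t)=R_{X(A)}(X_s,X_t)$, and for an interval $I$ put $M(I)=\max_{[s,t]\subset I}R_{[s,t]}(s,t)$. Every function $f$ satisfies
\begin{equation}\label{eq:osc}
(\osc_{X(I)}f)^2\le M(I)\cdot(\text{energy of $f$ in }X(I)).
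\end{equation}

\subsection{Beads}
A \emph{loop} is an interval $[s,t]$ with $s<t$ and $W_s=W_t$. A \emph{cut time} of an interval $I$ is a time that lies in no loop contained in $I$. Almost surely the cut times of a given interval accumulate at both of its endpoints \cite{Bu}. An interval $J=[\sigma,\tau]\subset I$ is a \emph{bead} of $I$ if $W(J^\circ)\cap W(I\setminus J^\circ)=\emptyset$.

We locate beads inside intervals called \emph{blocks}. If a block has at least two cut times in its middle third, their infimum and supremum bound a bead of the block, which we call \emph{its bead}. The two parts of the block on either side of this bead have disjoint images. Relative to a larger interval, a block is
\begin{itemize}
\item \emph{isolated} if every loop with an endpoint in its middle third is contained in the block;
\item \emph{cutting} if every loop meeting its middle third is contained in the block.
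\end{itemize}
The bead of an isolated block is a bead of the larger interval. The bead of a cutting block also separates the past from the future.

For a bead $J=[\sigma,\tau]$, let $J^\delta=[\sigma-\delta,\tau+\delta]$ and $R(J)=R_{J^\delta}(\sigma,\tau)$. Its \emph{ends} are $X[\sigma-\delta,\sigma+\delta]$ and $X[\tau-\delta,\tau+\delta]$. The other vertices of $X(J)$ are \emph{inner}. A lattice path \emph{traverses} $J$ if it has a subpath in $X(J^\delta)$ joining the two ends.

Let $A\subset[\delta,T-\delta]$, and consider the unit current in $X(A)$ between two sets of vertices. Let $v$ be its potential and $\mu(H)$ its energy in $X(H)$. Decompose the current into a random path $\Gamma$ along which $v$ decreases, so that $\Gamma$ uses each edge with probability equal to the current through it. Let $\iota(J)$ be the probability that $\Gamma$ traverses $J$.

\begin{lemma}\label{l:bead}
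Assume (C1), (C2), and $M(I)\le\varepsilon$ for $|I|\le2\delta$. Let $J,J_i$ be beads of $[0,T]$ with $J^\delta,J_i^\delta\subset A$ and no inner vertex in the source or sink. Suppose that $J_1,\dots,J_k$ have disjoint interiors.
\begin{enumerate}[(a)]
\item For intervals $H\subset A$, $\mu(H)\le P[\Gamma\text{ meets }X(H)]^2M(H)$ and $\osc_{X(H)}v\le M(H)$.
\item $\iota(J)\sqrt{R(J)}\le\sqrt{\mu(J^\delta)}+2\sqrt\varepsilon$.
\item For intervals $H\subset J^\delta$, $\mu(H)\le\iota(J)^2M(H)+4\varepsilon$.
\item If $H\subset A$ contains all $J_i^\delta$, then $\sum_i\mu(J_i^\delta)\le\mu(H)+3k\varepsilon$.
\item Suppose $A\setminus\bigcup J_i^\circ=A_1\cup A_2$ with $\dist(W(A_1),W(A_2))\ge\delta^{1/3}$. Then every path in $X(A)$ from $X(A_1)$ to $X(A_2)$ traverses some $J_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (C2), all neighbors of an inner vertex of $J$ lie in $X(J^\delta)$, and inner vertices of different $J_i$ are neither equal nor adjacent. Vertices that are not inner lie within $2\delta^{2/5}$ of $W(A_1\cup A_2)$. This gives (e).

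The energy $\mu(H)$ is the expected drop of $v$ along the edges of $\Gamma$ in $X(H)$. It is therefore at most $P[\Gamma\text{ meets }X(H)]\osc_{X(H)}v$, and (a) follows from \eqref{eq:osc}.

If $\Gamma$ does not traverse $J$, each of its maximal subpaths in $X(J^\delta)$ starts and finishes in the same end. Their total drop is at most $2\varepsilon$. Thus $\mu(H)\le\iota(J)\sqrt{M(H)\mu(H)}+2\varepsilon$, which gives (c).

For (d), the sets of edges with an inner endpoint are disjoint. By the argument for (a), the other edges of $X(J_i^\delta)$ carry energy at most $3\varepsilon$.

For (b), let $g$ be the potential in $X(J^\delta)$ with unit difference between $X_\sigma$ and $X_\tau$. It has energy $1/R(J)$ and varies by at least $1-2\sqrt{\varepsilon/R(J)}$ along a traversal. Average over $\Gamma$ and apply Cauchy--Schwarz.
\end{proof}

We next construct cutting blocks. We repeatedly use the fact that, if $g>0$ almost surely, then
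\begin{equation}\label{eq:pos}
\inf\{\E[g\psi]:\ 0\le\psi\le1,\ \E\psi\ge p\}>0\qquad\text{for every }p>0 .
\end{equation}

\begin{lemma}\label{l:steer}
Let $[a,b]\subset(0,1)$, $e\in\R^3\setminus\{0\}$ and $\epsilon>0$. Let $\bar W$ be the path from $W_0$ that has the increments of $W$ on $[a,b]$ and velocity $e$ elsewhere. Almost surely, given these increments, the following has positive probability: $|W-\bar W|<\epsilon$ on $[0,1]$, and every loop in $[0,1]$ of length at least $\epsilon$ is contained in $[a,b]$.
\end{lemma}

\begin{proof}
Lines are polar, so almost surely all loops of $\bar W$ are contained in $(a,b)$. By compactness, every path sufficiently close to $\bar W$ has the stated property. Apply the support theorem.
\end{proof}

In a \emph{marking}, disjoint blocks of length $\lambda$ are marked independently given $W$. Each is marked with probability $\psi$, a fixed function of its Brownian increments that vanishes if the block has no bead. We call $\E\psi$ the \emph{density}. Unless specified otherwise, the blocks are the intervals $[t,t+\lambda]$, where $t$ is a point of an independent Poisson process of rate $1/\lambda$ with no further point in $(t,t+\lambda]$.

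We shall also mark blocks according to the behavior of $X$ on their middle half. We then tacitly require that the first and last quarters contain endpoints of cells, which fails with negligible probability. By the construction of $X$, this is a marking in the above sense.

\begin{lemma}\label{l:tube}
Consider markings of density at least $p$.
\begin{enumerate}[(a)]
\item A given block of length $\lambda$ is marked and cutting in $[0,1]$ with probability at least $c(p)\lambda^\zeta$.
\item Let $|e|=1$, $\epsilon>0$ and $\lambda\le\lambda_0(p,\epsilon)$. With probability at least $c(p,\epsilon)$, we have $|W_t-W_0-te|\le\epsilon$ on $[0,1]$ and some marked block in $[\frac13,\frac23]$ is cutting in $[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Rescale so that the block is $[0,1]$, extend $W$ to both sides, and condition on the increments in the block. Let $h$ be large, depending on them. By Lemma~\ref{l:steer}, with positive probability the block is cutting in $[-1,2]$, and $W$ is within $1$ of motion with velocity $he_1$ on $[-1,0]$ and on $[1,2]$.

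Consider the two continuations of duration $t=1/\lambda$, where we may assume $t\ge h^2$. It suffices that they avoid each other, that the forward one avoids $F=W[-1,\frac23]$, and that the backward one avoids $W[\frac13,2]$. By \eqref{eq:zeta}, they avoid each other with probability at least $c(h^2/t)^\zeta$. The set $F$ is within bounded distance of a segment of length $h$, so $\capa F=o(h)$ as $h\to\infty$. By the strong Markov property and \eqref{eq:zeta}, hitting $F$ before time $t/2$ and then avoiding the other continuation has probability $o(1)(h^2/t)^\zeta$. Hitting $F$ after time $t/2$ has probability $o(h)t^{-1/2}$. The backward continuation is treated in the same way. Thus the block is cutting with conditional probability at least $g\lambda^\zeta$, where $g>0$ depends only on its increments. Apply \eqref{eq:pos}.

(b) Count the marked cutting blocks in $[\frac13,\frac23]$. By (a), the mean is at least $c\lambda^{\zeta-1}$. If two blocks at distance $d\ge4\lambda$ are cutting, then around each of them the past and future of duration $d/4$ are disjoint. These two events are independent, and each has probability at most $C(\lambda/d)^\zeta$. As $2\zeta<1$, the second factorial moment is at most $C\lambda^{2\zeta-2}$. So such a block exists with probability at least $c(p)$.

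Apply this, rescaled, to the interval $[\frac12,\frac12+w]$. Take $w\le\min(\frac16,\frac\epsilon4)$ so small that we may also require its image to have diameter at most $\epsilon/4$. Lemma~\ref{l:steer} with accuracy $w/3$ and \eqref{eq:pos} finish the proof.
\end{proof}

\begin{proposition}\label{p:reg}
We have $a_n\ge cb_n$, $\liminf_na_{Kn}/a_n\ge cK^{1-\zeta}$ for $K\in\mathbb N$, and
\begin{equation}\label{eq:reg}
b_k\le C_0(k/n)^{1/3}b_n\qquad\text{for all }k\le n .
\end{equation}
Moreover, there is $p>0$ such that, for small $\delta$ and unit edge resistances, a block of length $\lambda\in[\delta^{1/100},1]$ has a bead with $R(J)\ge p\,b_{\lambda n}$ with probability at least $p$.
\end{proposition}

\begin{proof}
We first prove the last claim assuming \eqref{eq:reg} at the scale $\lambda n$, with $p=p(C_0)$. Rescale so that the block is $[0,1]$ and $b_{\lambda n}$ is the unit of resistance. By Lemma~\ref{l:tail}, the maximum of $M$ over intervals of length $h\ge\delta$ has mean at most $Ch^{1/3}\log(2/h)$. On the other hand $\E M[\frac13,\frac23]\ge\frac14$. Rounding times to a fine but fixed grid, we find $c_1>0$ and an interval $[a,b]\subset[\frac13,\frac23]$ from a fixed finite list with $\P[R_{[a,b]}(a,b)\ge3c_1]\ge4c_1$.

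Choose $\epsilon_1<(b-a)/2$ so that $M[a,a+\epsilon_1]$ and $M[b-\epsilon_1,b]$ are at most $c_1$ with probability $1-c_1$. Let $J'$ be the closed interval spanned by the cut times of $[a,b]$ in $[a+\epsilon_2,b-\epsilon_2]$. Choose $\epsilon_2$ so that $J'\supset[a+\epsilon_1,b-\epsilon_1]$ with probability $1-c_1$. Then $R(J')\ge c_1$ on an event of probability at least $c_1$ that is independent of the increments of $W$ outside $[a,b]$. By Lemma~\ref{l:steer} and \eqref{eq:pos}, with probability bounded below this event occurs and these cut times are cut times of the whole block. Then $J'\subset J$, and Lemma~\ref{l:bead}(b),(e) give $R(J)\ge c_1/2$ outside an event of probability $o(1)$.

Now let $n$ be large and satisfy \eqref{eq:reg}. Mark the unit blocks $[i,i+1]\subset[K,2K]$ with $R(J)\ge pb_n$. The beads of those that are cutting in $[0,3K]$ are in series. Lemmas~\ref{l:tube}(a) and~\ref{l:bead}(b),(d),(e) give
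\begin{equation}\label{eq:grow}
a_{Kn}\ge c(C_0)K^{1-\zeta}b_n .
\end{equation}
Call $n$ a record if it satisfies \eqref{eq:reg} with $C_0=1$. There are infinitely many records because $b_n\ge c\sqrt n$. For a large fixed $K$, \eqref{eq:grow} shows that every large record $n$ is followed by another one in $(n,Kn]$. This gives \eqref{eq:reg} for all $n$. The other claims follow from \eqref{eq:grow}.
\end{proof}

\subsection{Independence across scales}
Fix $x$, and put $r_j=16^{-j}r_0$ for $1\le j\le k$. A \emph{$j$-passage} begins when the path enters $\{2r_j\le|y-x|\le8r_j\}$ and ends when it next leaves $\{r_j<|y-x|<16r_j\}$.

Let $Y$ be a Brownian motion, or a simple random walk on $\Z^3$ or on a torus of side at least $8r_0$. For walks, assume that $r_k$ exceeds a large constant. Suppose that $Y$ starts outside $\B(x,2r_0)$, and that its number of crossings from $\partial\B(x,2r_0)$ to $\B(x,r_0)$ has an exponential tail. In $\R^3$ and $\Z^3$ this is automatic. Let $\E_j$ refer to an infinite path in $\R^3$ or $\Z^3$ started from the harmonic measure of $\B(x,8r_j)$.

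\begin{lemma}\label{l:scales}
For every $D$ there is $\eta>0$ with the following property. Given $Y$, declare each level $j$ bad independently with a probability $\Phi_j$ that depends only on the sequence of $j$-passages and vanishes if there is none. If $\E_j\Phi_j\le\eta$ for all $j$, then
\[
\P\big[\text{$Y$ ends outside $\B(x,2r_0)$ and at least $k/100$ levels are bad}\big]\le Ce^{-Dk}.
\]
For Brownian motion, $\sum_jr_j^{-2}\,|\{t:Y_t\in\B(x,20r_j)\}|$ has an exponential tail, uniformly in $k$.
\end{lemma}

\begin{proof}
From level $j$, the path reaches level $j+1$ before level $j-1$ with probability at most $\frac13$. Each stay at a level consists of a geometrically bounded number of passages. So the total number of passages has an exponential tail, and exceeds $C_1k$ with probability at most $Ce^{-Dk}$ for some $C_1$. The time from the start of a $j$-passage until the next passage or the exit of $\B(x,2r_0)$ is $r_j^2$ times a variable with uniformly exponential tails. The total time in $\B(x,2r_0)$ is similarly of order $r_0^2$. This proves the second claim.

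There are at most $4^m$ possibilities for the list of spheres on which the first $m$ passages start. The list determines on which side each passage ends, and at each level the last passage ends on the outer side. By the Harnack inequality, given the past, the starting point of a passage has density at most $C$ with respect to harmonic measure on its sphere. Under $\E_j$, the corresponding densities and the final escape probability are at least $c$. Hence a given list occurs, with a given set of $k'$ levels bad, with probability at most $C^m\eta^{k'}$. Sum over lists with $m\le C_1k$ and over sets of levels, and take $\eta$ small.
\end{proof}

\section{Separation by beads}\label{sec:sep}

In this section $W$ starts uniformly on $\{|y|=8\}$ and runs forever.

\begin{theorem}\label{thm:sep}
Let $p,\eta>0$, $\lambda\le\lambda_0(p,\eta)$, and take any marking of density at least $p$. Delete $W(J^\circ)$ from $W[0,\infty)$ for the bead $J$ of every marked isolated block whose image lies in $\{4<|y|<5\}$. With probability at least $1-\eta$, no continuum in the remaining set crosses this annulus.
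\end{theorem}

\subsection{Independent holes}
We first cut the path by holes that are independent of it.

\begin{lemma}\label{l:holes}
Delete each ball $\B(x,4/L)$, $x\in L^{-1}\Z^3\cap\B(0,20)$, independently with probability $L^{-1/4}$. The probability that the rest of $W[0,\infty)\cap\B(0,7)$ contains a continuum of diameter at least $\frac12$ tends to $0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Let $\phi$ be the Gaussian free field on the cable graph of $\Z^3$. We use two known facts.
\begin{enumerate}[(i)]
\item For $h>0$, the field $\phi+h$ can be built from a free field $\phi'$ and independent interlacements at level $h^2/2$. It equals $\phi'$ on the sign clusters of $\phi'$ that the interlacements miss. It is positive on the interlacements and on the other sign clusters \cite{Lu,Sz2}.
\item The set $\{\phi\ge0\}$ connects $[-r,r]^3$ to $\partial[-r',r']^3$ with probability at most $C(r/r')^{1/2}$ \cite[Theorem~1.2]{CD}.
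\end{enumerate}

Let $m$ be a large integer, $r=mL$ and $t=r/\log^3L$. Delete each cube $Q_x=x+(-m,m)^3$, $x\in m\Z^3\cap\B(0,20r)$, independently with probability $1-e^{-s}$. Consider the edges in $\B(0,10r)$ that avoid the deleted cubes and on which $\phi>h$. Let $E$ be the event that they have a component whose vertex set has capacity at least $t$, and let $F(s,h)=\P[E]$. All constants below are independent of $m$.

Sign clusters are the clusters of a Poisson loop soup \cite{Lu}. Reveal those that meet a box one at a time. The loops that avoid the revealed clusters are dominated by a fresh soup. By (ii), the number of clusters crossing an annulus of large fixed aspect ratio is therefore dominated by a geometric variable. A set of capacity $t$ has diameter at least $ct$. So on average at most $C(r/t)^3$ sign clusters of capacity at least $t$ meet $\B(0,10r)$. Each is missed by the interlacements with probability at most $e^{-h^2t/2}$. By (i) and symmetry,
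\begin{equation}\label{eq:F0}
F(0,h)\le C(r/t)^3e^{-h^2t/2},\qquad h>0 .
\end{equation}

Let $E^x\subset E$ be the event $E$ with $Q_x$ also deleted. Then $-\partial_sF=\sum_x\P[E\setminus E^x]$. The functions $f_x(y)=\prod_i(1-|y_i-x_i|/m)_+$ sum to $1$ on $\B(0,10r)$. The Cameron--Martin formula gives
\[
-\partial_hF=\sum_x\E[1_E\,\xi_x],\qquad \xi_x=\sum_e\nabla_ef_x\nabla_e\phi .
\]
The Gaussian variable $\xi_x$ has variance at most $Cm$, and its covariance with $\phi_y$ is $f_x(y)$. It is thus independent of the field outside $Q_x$, and hence of $E^x$. So we may replace $1_E$ by $1_{E\setminus E^x}$. Truncating $\xi_x$ at $\sqrt m\log L$, we obtain
\[
-\partial_hF\le\sqrt m\log L\,\big(-\partial_sF+L^{-1}\big).
\]
Put $h=L^{-1/4}/(2\sqrt m\log L)$ and integrate along the segment from $(0,h)$ to $(L^{-1/4},-h)$. Since $h^2t=\sqrt L/(4\log^5L)$, \eqref{eq:F0} shows that $F(L^{-1/4},-h)\to0$ as $L\to\infty$, uniformly in $m$.

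By (i), $\{\phi>-h\}$ contains interlacements at level $h^2/2\gg1/r$. With probability tending to $1$, it therefore contains a walk started from the harmonic measure of $\B(0,8r)$. Fix $T$ and $L$, couple this walk with $W$ using $n=r^2$, and let $m\to\infty$.

Split $[0,T]$ into intervals of length $(L\log L)^{-2}$. With probability tending to $1$ as $L\to\infty$, each has a Brownian image of diameter at most $1/(10L)$ and carries a piece of the walk of capacity at least $cm/\log^2L$. For the latter, apply \eqref{eq:cap} to $\log^2L$ independent subintervals.

Suppose that a continuum as in the statement exists in $W[0,T]$. Take the intervals whose images meet it, together with their neighbors. By (C2), the corresponding pieces of the walk form a connected set, and this set avoids the deleted cubes. Among them are $cL$ pieces such that the $i$th and $j$th are at distance at least $c|i-j|m$. The average of their normalized equilibrium measures has energy at most $C\log^2L/r$. So the set has capacity at least $t$, and $E$ occurs. This proves the lemma for $W[0,T]$, and transience lets $T\to\infty$.
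\end{proof}

\subsection{Proof of Theorem~\ref{thm:sep}}
\emph{Step 1: separating the holes.}
Generate the holes of Lemma~\ref{l:holes} in two rounds. First choose candidates with probability $L^{-1/8}$, and then delete each candidate with probability $L^{-1/8}$. With probability tending to $1$, no ball of radius $L^{-1+1/48}$ contains more than $48$ candidates. Fix a set of candidates with this property for which the conclusion of the lemma holds.

Let $b=10^{-4}$ and start from the candidate balls. Whenever the closed $L^b$-fold enlargements of two balls meet, replace both by the $3L^b$-fold enlargement of the larger one. A ball made from $k$ candidates has radius at most $4L^{-1}(3L^b)^{k-1}$. For $k\le96$ this is less than $L^{-1+1/48}$, so $k$ never exceeds $48$.

We end with at most $CL^3$ balls, called \emph{cores}. Their $L^b$-fold enlargements $U_i$ have disjoint closures and radii at most $L^{-1/2}$. The conclusion of Lemma~\ref{l:holes} holds when each core is deleted independently with probability $L^{-1/9}$.

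Add to each of the sets $\{|y|\le4\}$ and $\{|y|\ge5\}$ the balls $\bar U_i$ that meet it. A closed set \emph{crosses} if it contains a continuum joining the two enlarged sets within the closure of their complement. We treat the remaining balls $U_i$ one at a time. In each, we replace the random deletion of the core by the deletion of the open beads of all marked isolated blocks with image in $U_i$.

At the step for $U_i$, let $E$, $E^{\rm core}$ and $E^{\rm bead}$ be the crossing events when in $U_i$ we delete nothing, the core, or the beads. We claim that, for large $L$ and $\lambda\le\lambda_0(p,L)$,
\begin{equation}\label{eq:swap}
\P[E\setminus E^{\rm core}]\le C(p)\log L\ \P[E\setminus E^{\rm bead}]+L^{-4}.
\end{equation}
Since $L^{-1/9}\log L\to0$, each replacement then increases the crossing probability by at most $L^{-4}$. The theorem follows by taking $L$ large.

\smallskip
\emph{Step 2: finding a convenient scale.}
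We use Lemma~\ref{l:scales} with $k\asymp\log L$ levels between the core and $\partial U_i$. At level $j$, rescale so that the center is $0$ and $3r_j=1$. An \emph{inner arc} runs from a hit of the unit sphere to the next hit of $\{|y|=1+\gamma\}$. Let $O$ be the union of the remaining, outer, arcs. Call the level \emph{tame} if the following hold.
\begin{enumerate}[(1)]
\item There are at most $k_0$ inner arcs.
\item Every point of $O\cap\bar\B(0,1+\gamma)$ is joined within $O\cap\bar\B(0,2)$ to an endpoint of an inner arc.
\item For each endpoint $y$ of an inner arc, let $Z_y$ be the closed $\epsilon$-neighborhood of the segment $[0,y]$. These tubes are disjoint outside $\B(0,\frac14)$, and $Z_y$ meets $O$ only in the component of $y$ in $O\cap\bar\B(0,2)$.
\end{enumerate}
Tameness depends only on the $j$-passages. Its probability is close to $1$ if we take $\gamma$ small, then $k_0$ large, then $\epsilon<\gamma/20$ small. For (2), note that for small $\gamma$ every excursion from $\{|y|=2\}$ that reaches radius $1+\gamma$ also reaches radius $1$. For (3), almost surely the endpoints have different directions and $[0,y]$ meets $O$ only at $y$. This is because lines are polar and hitting distributions have densities.

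By Lemma~\ref{l:scales}, we can fix $\gamma,k_0,\epsilon$, independently of $L$, so that some level is tame with probability at least $1-L^{-4}$.

\smallskip
\emph{Step 3: resampling.}
Fix a level. Condition on the outer arcs, their blocks and marks, and the deletions in the other balls. Let $O'$ be what these deletions leave of $O$. The inner arcs are then independent marked Brownian motions conditioned on their exit points. On $E\setminus E^{\rm core}$, the set $O'$ does not cross but $O'\cup\bar\B(0,1+\gamma)$ does. Suppose that this holds and that the level is tame. To prove \eqref{eq:swap}, it suffices to show that $E\setminus E^{\rm bead}$ has conditional probability at least $c(p)$.

We ask each inner arc, from $y$ to $y'$, to do the following.
\begin{itemize}
\item In unit time it moves to the center as in Lemma~\ref{l:tube}(b), with $e=-y$ and accuracy $\epsilon/8$.
\item For another unit of time it stays in $\B(0,\epsilon/4)$, where the arcs intersect so that their union is connected.
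\item In unit time it moves out as in Lemma~\ref{l:tube}(b), with $e=y'/|y'|$ and accuracy $\epsilon/8$.
\item It then reaches $y'$ within $Z_{y'}\setminus\B(0,\frac34)$.
\end{itemize}
On the first three stages the conditioned law has density bounded below with respect to Wiener measure. The last stage has conditional probability bounded below. So all this happens with probability at least $c(p)$.

On this event, (2) shows that $E$ occurs. The two marked cutting blocks on each arc are isolated in the whole path, because the tubes are disjoint there and $O$ avoids the open unit ball. Deleting their open beads leaves a central part disjoint from everything else, and one stub at each endpoint. The stubs are disjoint, and by (3) each meets only one component of $O'$. So $E^{\rm bead}$ does not occur. \qed

\begin{corollary}\label{c:annulus}
For $\eta>0$ there is $c>0$ such that the following holds for large $r$. In the range of a walk started from the harmonic measure of $\B(0,8r)$, the resistance between $\B(0,3r)$ and $\B(0,6r)^c$ is at least $c\,a_{r^2}$ with probability at least $1-\eta$.
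\end{corollary}

\begin{proof}
Take $n=r^2$ and a small fixed $\lambda$, and mark the blocks with $R(J)\ge pb_{\lambda n}$. The rescaled time of the last visit to $\B(0,7r)$ is tight. By Theorem~\ref{thm:sep} and Lemma~\ref{l:bead}(e), with high probability every crossing path traverses one of a bounded number of marked beads. One of them has $\iota(J)\ge c$. Apply Lemma~\ref{l:bead}(b).
\end{proof}

\section{Proof of the resistance asymptotics}\label{sec:res}

Let $n,n'\ge\delta^{-6q}$. Construct the corresponding walks $X,X'$ independently given $W$, with edge resistances $1/a_n$ and $1/a_{n'}$. Primes refer to $X'$.

\begin{proposition}\label{p:comp}
For $A,s,t$ as in Theorem~\ref{thm:res}, with probability at least $1-C\delta^c$,
\[
R'_A(s,t)\le\big(1+C\log^{-2}(1/\delta)\big)R_A(s,t)+C\delta^c .
\]
The constants are uniform when $A=[s,t]$, $s=1$ and $t\in[2,3]$.
\end{proposition}

\begin{proof}
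Fix $T$ with $A\subset(0,T)$. Let $Z$ consist of $0,T,s,t$ and the endpoints of $A$. The proof is unaffected if $s$, $t$ and these endpoints are moved by at most $\delta$ for either walk. So we may ignore the difference between Brownian time and the number of steps.

Multiply the resistances of $X$ by some $\varrho\in[1,2]$. We prove that either the stated inequality or the one with $R$ and $R'$ exchanged holds, and that the choice does not depend on $(A,s,t)$. This suffices. Indeed, for the endpoints of a unit interval the two resistances have means $\varrho$ and $1$ and exponential tails. So the exchanged inequality is impossible for $\varrho=1+C'\log^{-2}(1/\delta)$ with $C'$ large.

Let $\theta=2^{-8}$. We use blocks of length $\theta^l$, where the \emph{level} $l$ lies in one of the seven \emph{bands} $(j,2j]$ with $j=j_*,4j_*,\dots,4^6j_*$. Here $j_*\asymp\log(1/\delta)$ is chosen so that all blocks are longer than $\delta^{1/100}$.

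Put $\varepsilon=\delta^{1/4}$ and $\delta_1=\theta^{j_*/4}$. Call the intervals $A\cap[z-2\delta_1,z+2\delta_1]$, $z\in Z$, \emph{special}. Outside an event of probability $C\delta^c$, the following hold for both walks:
\begin{itemize}
\item (C1)--(C3) and the hypothesis of Lemma~\ref{l:bead};
\item $M,M'\le\delta_1^{1/4}$ on special intervals;
\item $|W_y-W_z|\ge\delta_1$ whenever $z\in Z$ and $|y-z|\ge\delta_1$.
\end{itemize}
There are at most $C\delta^{-1/100}$ blocks, so all the errors in Lemma~\ref{l:bead} sum to $O(\delta^c)$.

\smallskip
\emph{Step 1: the marking.}
Let $\cc_l=\max(\varrho\,b_{\theta^ln}/a_n,\ b_{\theta^ln'}/a_{n'})$. Call a block of level $l$ \emph{strong} if its bead satisfies $\max(R(J),R'(J))\ge p\cc_l$, and
\begin{equation}\label{eq:strong}
M(H)+M'(H)\le K_0(|H|/\theta^l)^{1/4}\cc_l
\end{equation}
for all intervals $H$ in its middle half with $|H|\ge\delta$. By Proposition~\ref{p:reg} and Lemma~\ref{l:tail}, this has probability at least $p/2$ if $K_0$ is large.

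So at each level, one of the inequalities $R'(J)\le R(J)$ and $R(J)\le R'(J)$ holds on a strong block with probability at least $p/4$. The same inequality works for at least half of the levels in each of four bands. By symmetry, suppose it is $R'(J)\le R(J)$. Keep only these four bands, numbered $1,\dots,4$ in increasing order. At the corresponding levels, mark the strong blocks with $R'(J)\le R(J)$.

Call the bead $J$ of an isolated block of length $\lambda$ \emph{$K$-regular} if
\begin{itemize}
\item the two sides of $J$ in the block have images at distance at least $\sqrt\lambda/K$;
\item for every $h<1$, the times in $J$ at which $W$ is within $h\sqrt\lambda$ of $W([0,T]\setminus J)$ are covered by $K$ intervals of length $h^{1/(4q)}\lambda$.
\end{itemize}
Almost surely each such bead is $K$-regular for some $K$. Indeed, by Lemma~\ref{l:near} and Borel--Cantelli, for small $h$ the times in question have images within $h^{1/(3q)}\sqrt\lambda$ of $W_\sigma$ or $W_\tau$. Also, a ball of radius $w$ is visited at eight times with mutual distances at least $w$ with probability $O(w^{7/2})$. So almost surely, for small $w$, the preimage of every ball of radius $w$ is covered by seven intervals of length $Cw$.

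Call a bead \emph{usable} if its block is marked and isolated and the bead is $K$-regular.

\smallskip
\emph{Step 2: good intervals.}
An interval of \emph{rank} $l$ is one of the form $I=[i\Lambda\theta^l,(i+1)\Lambda\theta^l)$. Let $I^*$ be its union with its two neighbors, and let $r_l=K_1\sqrt{\Lambda\theta^l}$. Call $I$ \emph{good} if:
\begin{enumerate}[(i)]
\item $\diam W(I^*)\le r_l$ and $M(I^*)+M'(I^*)\le K\cc_l$;
\item $W$ spends time at most $K\theta^l$ within distance $15r_l$ of $W(I)$;
\item some family $\mathcal C(I)$ of usable beads of level $l$ has its blocks mapped into the $7r_l$-neighborhood of $W(I)$, and deleting these open beads splits $W[0,T]$ into two sets at distance at least $r_l/K$, one containing $W(I^*)$ and the other containing everything outside this neighborhood.
\end{enumerate}
Let $A^\circ=\{y\in A:\dist(y,Z)\ge\delta_1\}$. We claim that $K_1,\Lambda,K$ can be chosen, in this order, so that with probability $1-C\delta^c$ every $y\in A^\circ$ lies in at least $j/4$ good intervals with rank in each retained band $(j,2j]$.

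For (i), let $Y$ be one of $M$, $M'$ and $\diam W(\cdot)$, and let $y_l$ be its mean on an interval of rank $l$. Given the cells, $Y$ is independent on disjoint intervals. It is subadditive, has exponential tails on the scale $y_l$, and $y_{l+i}\le C\theta^{i/3}y_l$. For a nested sequence $(I_l)$, decompose each $I_l^*\setminus I_{l+1}^*$ into intervals of rank $l+1$. This bounds $\sum_lY(I_l^*)/y_l$ by a sum of $Cj$ independent variables with uniformly exponential tails. So the sum is at most $C(D)j$ except with probability $e^{-Dj}$. Take a union bound over the $e^{O(j)}$ nested sequences. For large $K_1$ and $K$, (i) fails at no more than $3j/100$ ranks.

For (ii) and (iii), apply Lemma~\ref{l:scales} with the radii $r_l$ at the $e^{O(j)}$ points of a grid of mesh $r_{2j}$ in $\B(0,j)$. Take $\Lambda$ so large that Theorem~\ref{thm:sep} applies to blocks of relative length $\theta^l/r_l^2$. For this fixed relative length there are finitely many blocks in the annulus. So for large $K$, with high probability all isolated beads there are $K$-regular, and every separating family leaves a gap of at least $r_l/K$. These events concern only the passages at one level and the blocks on them. Blocks in different annuli are disjoint, so their marks are independent given $W$. The lemma shows that (ii) and (iii) each fail at no more than $j/100$ of the ranks that carry marks. The claim follows.

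\smallskip
\emph{Step 3: beads carry almost all the energy.}
We may assume that $R:=R_A(s,t)$ is finite. Use the notation of Lemma~\ref{l:bead} for the current from $X_s$ to $X_t$, and put $w(J)=\iota(J)^2R(J)$. Consider only usable beads whose blocks lie in $A\setminus Z$. Go through them in order of increasing level, and \emph{select} a bead unless its interior meets one already selected.

Let $\Omega_i$ be the sum of $w(J)$ over the beads selected in band $i$. By Lemma~\ref{l:bead}(b),(d),
\begin{equation}\label{eq:total}
\Omega_1+\dots+\Omega_4\le R+C\delta^c .
\end{equation}
Let $A_i$ be $A^\circ$ minus the beads selected in bands $1,\dots,i$. The \emph{cost} of an interval $I$ is $\iota_I^2(M(I^*)+M'(I^*))$, where $\iota_I=P[\Gamma\text{ meets }X(I^*)]$.

Let $I$ be a good interval of rank $l$ in band $i$ that meets $A_i$. The blocks of $\mathcal C(I)$ contain no point of $Z$, so each lies in $A$ or is disjoint from it. Discard the latter. By Lemma~\ref{l:bead}(e), $\iota_I\le\sum_{J\in\mathcal C(I)}\iota(J)$. By (ii), $\mathcal C(I)$ has bounded size, and each bead belongs to $\mathcal C(I)$ for boundedly many $I$. Since $R(J)\ge p\cc_l$, the total cost of these intervals of rank $l$ is at most $C$ times the total weight of the beads they use.

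A used bead $J_1$ of level $l$ is either selected or overlaps a selected bead $J$ of some level $l'<l$. Fix $J$ and $l$. Let $\tilde J$ be the union of $J$ and the beads of level $l$ that overlap it. This is a bead, and $\iota(\tilde J)\le\iota(J)$ by regularity and Lemma~\ref{l:bead}(e). The image of each used $J_1$ is within $8r_l$ of $W(A_i)$, and $A_i$ is disjoint from $J$. By regularity, the sets $J_1^\delta$ are therefore contained in $K$ subintervals of $\tilde J^\delta$ of length at most $C\theta^{l'+(l-l')/(8q)}$. By \eqref{eq:strong} and Lemma~\ref{l:bead}(b)--(d), their total weight is at most $C\theta^{c(l-l')}w(J)$, up to negligible errors.

This bound is summable in $l$, and different bands are at least $2j_*$ apart. So the total cost of the good intervals in band $i$ that meet $A_i$ is at most $C\Omega_i+C\delta^c(1+R)$.

For $k\le j/4$, assign to each point of $A_i$ its $k$th good interval in the band. This gives $\lfloor j/4\rfloor$ covers of $A_i$ by disjoint intervals, and no interval appears in two covers. The cheapest cover $\mathcal P_i$ has cost
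\[
\mathcal K_i\le Cj_*^{-1}\Omega_i+C\delta^c(1+R).
\]
For a bead $J$ selected in band $i+1$, the set $J^\delta$ lies in a special interval or in $I^*$ for some $I\in\mathcal P_i$. Lemma~\ref{l:bead}(a),(b),(d) give $\Omega_{i+1}\le\mathcal K_i+C\delta^c$. Hence
\begin{equation}\label{eq:cost}
\mathcal K_4\le Cj_*^{-4}R+C\delta^c .
\end{equation}

\smallskip
\emph{Step 4: transfer to $X'$.}
Suppose first that $R':=R'_A(s,t)$ is finite. Let $v'(y)$ be the potential at $X'_y$ of the unit current from $X'_s$ to $X'_t$. By (C2), $v'$ differs by at most $2\varepsilon$ at two close times, unless both lie in one special interval.

Delete from $\Gamma$ the inner vertices of selected beads. Represent each remaining vertex by a time that lies in an interval of $\mathcal P_4$, in a special interval, or within $\delta$ of an endpoint of a selected bead. Consecutive values of $v'$ then differ by at most $C\varepsilon$, except within a special interval or across a traversed bead. So the segment between $v'(s)$ and $v'(t)$ is covered, up to total length $C\delta^c$, by the convex hulls of $v'(I)$ for the intervals $I\in\mathcal P_4$ met by $\Gamma$ and of $\{v'(\sigma),v'(\tau)\}$ for the traversed selected beads. Averaging over $\Gamma$ gives
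\[
R'\le\sum_{J\text{ selected}}\iota(J)\sqrt{R'(J)\mu'(J^\delta)}+\sum_{I\in\mathcal P_4}\iota_I\sqrt{M'(I)\mu'(I)}+C\delta^c .
\]
The same covering argument, applied to the indicator of a component of $X'(A)$, shows that $R'$ is indeed finite.

We have $R'(J)\le R(J)$ for selected beads, $\sum_J\mu'(J^\delta)\le R'+C\delta^c$, and $\sum_I\mu'(I)\le6R'$ by (C3). Cauchy--Schwarz, \eqref{eq:total} and \eqref{eq:cost} give $R'\le(1+Cj_*^{-2})R+C\delta^c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Construct the walks for all $n$ independently given $W$. By Proposition~\ref{p:comp}, used in both directions, the normalized resistances are Cauchy in probability. By Kolmogorov's zero-one law, applied given $W$, the limit is a function of $W$. This proves (b).

Taking expectations and using Lemma~\ref{l:tail}, we get
\[
\big|a_{tn}/a_n-a_{tn'}/a_{n'}\big|\le C\log^{-2}n\qquad\text{for }n'\ge n,\ t\in[1,2].
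\]
The limit of $a_{tn}/a_n$ is multiplicative in $t$, and is bounded above and below on $[1,2]$. So it equals $t^{\beta/2}$ for some $\beta$. The errors are summable along $n=2^k$, so $2^{-k\beta/2}a_{2^k}$ has a positive finite limit. Uniformity in $t$ extends this to all $n$. Proposition~\ref{p:reg} gives $\beta\ge2(1-\zeta)>1$. Finally, the resistance is at most the length of the loop erasure, which gives the known bound $a_n\le n^{5/6+o(1)}$ \cite{BL}.
\end{proof}

\section{Homogenization}\label{sec:hom}

From now on $u\to0$ and $uN\to\infty$ along an arbitrary sequence. Put $L=\lceil uN\rceil$, $\ell=N/L$ and $n=\lfloor\ell^2\rfloor\sim u^{-2}$. Shrink the torus by the factor $\ell$, so that it is tiled by unit cubes $Q_z$ centered at $z\in(\Z/L\Z)^3$.

Cut the walk into $(1+o(1))L^3$ \emph{pieces} of $n$ steps, the last one possibly shorter. Give the edges resistance $1/a_n$, and let $\En$ be the energy on $\range$. For a region $U$, let $G_U$ be the graph induced by the pieces contained in $U$, with energy $\En_U$.

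Let $v_z$ be the starting point of a piece that is nearest to $z$. Let $V_z$ consist of the vertices in $Q_z$, their neighbors, and the points $v_{z'}$ with $|z'-z|\le1$. For a function $f$ on $\range$, put $F(z)=f(v_z)$.

\subsection{Local estimates}

\begin{lemma}\label{l:local}
There are random variables $\rho_z\ge1$, all of whose moments are bounded uniformly in $z,u,N$, such that:
\begin{enumerate}[(a)]
\item At most $\rho_z$ pieces meet $V_z$, and they lie in $\B(z,\rho_z)$. The set $V_z$ has resistance diameter at most $\rho_z$ in $G_{\B(z,\rho_z)}$.
\item There is a linear map $\Pi$ from functions on $(\Z/L\Z)^3$ to functions on $\range$ such that $\Pi g(x)$ is a weighted average of $g$ over $\B(x,3)$. The energy of $\Pi g$ on the edges touching $Q_z$ is at most $\rho_z\operatorname{Lip}(g)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that $\rho_z=r^{20}$ works outside an event of probability $O(r^{-D})$, for every $D$.

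(a) From any starting point, the expected number of pieces that start in a given ball of radius $r\ge1$ is at most $Cr^3$. So the $k$th moment of this number is $O(r^{3k})$. The diameter of a piece and its value of $M$ have exponential tails. If $r>L^{1/4}$, we can therefore use the whole graph.

Let $r\le L^{1/4}$. We may assume that at most $r^9$ pieces meet $\B(z,4r^{5/2})$, each with diameter and $M$ at most $r/2$. Extend each piece meeting $\B(z,2r)$ to a strand of $r^4$ consecutive pieces. We may assume that all these strands have diameter at most $r^{5/2}$ and capacity at least $cr^{3/2}$. For the latter, apply \eqref{eq:cap} to $r$ disjoint parts of a strand.

Fix two strands, and a quarter of the total time disjoint from both. Given the walk outside this quarter, its middle third has bounded density with respect to the stationary walk. Except with probability $Ce^{-cL}$, it makes $cL$ excursions from $\B(z,L/8)$ to $\partial\B(z,L/4)$. Given the past, each excursion hits the first strand, and then the second before leaving $\B(z,4r^{5/2})$, with probability at least $c(r^{3/2}/L)(r^{3/2}/r^{5/2})$. So the strands are joined in this ball except with probability $Ce^{-c\sqrt r}$. Sum over pairs, whose expected number is $O(r^6)$. Similarly, the walk hits $\B(z,r/2)$ except with probability $Ce^{-cr}$, and then $V_z\subset\B(z,2r)$. This proves (a).

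(b) It suffices to find $\chi_z$ with values in $[0,1]$ and energy $O(r^{16})$ that equals $1$ on $Q_z$ and vanishes outside $\B(z,3)$. We then take $\Pi g=\sum_zg(z)\chi_z/\sum_z\chi_z$.

If $r>\ell^{1/4}$, use the indicator of $Q_z$. Otherwise cover $Q_z$ by $Cr^6$ balls of radius $r^{-2}$. Around each, apply Lemma~\ref{l:scales} and Corollary~\ref{c:annulus} to the scales between $r^{-2}$ and $r^{-1}$. To do so, extend the walk in both time directions until it is outside the outermost ball, which only decreases resistances. The number of crossings in that lemma has bounded mean from every starting point, hence an exponential tail. We obtain for each ball a cutoff function of energy at most $Ca_n/a_{r^{-4}n}\le Cr^4$. Let $\chi_z$ be their maximum.
\end{proof}

Since $\sum_z\rho_z^{-4}1_{\{|z-y|\le\rho_z\}}\le C$ for every $y$, part (a) gives
\begin{equation}\label{eq:coer}
\sum_z\rho_z^{-5}(\osc_{V_z}f)^2\le C\En(f).
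\end{equation}

\subsection{The cell problem}
Let $\square$ be a box made of $m^3$ unit cubes. Let $\square^-$ be its set of sites at distance at least $\sqrt m$ from the complement. Call $\square$ \emph{regular} if $\rho_z\le m^{1/6}$ at all its sites. In that case \eqref{eq:coer} holds with the sum over $\square^-$ and with $\En_\square$. Define a quadratic form by
\[
\xi\cdot\NN_\square\xi=\sup_f\Big(2\sum_{z,\,z+e_i\in\square^-}\xi_i\big(F(z+e_i)-F(z)\big)-\En_\square(f)\Big),\qquad\xi\in\R^3 .
\]
Here $v_z$ is chosen among the pieces contained in $\square$, which makes no difference for regular boxes.

Let $\hat\NN_\square=\omega(m^{-4}\operatorname{tr}\NN_\square)\NN_\square$, where $\omega:[0,\infty]\to[0,1]$ is continuous, equals $1$ on $[0,1]$ and vanishes on $[2,\infty]$. Put $\hat\NN_\square=0$ if the box contains no piece. For large regular boxes, \eqref{eq:coer} gives $\operatorname{tr}\NN_\square\le C\sum_{z\in\square}\rho_z^5\le m^4$, so $\hat\NN_\square=\NN_\square$. Irregular boxes have superpolynomially small probability. Hence $m^{-3}\hat\NN_\square$ is bounded in $L^2$, uniformly in all parameters.

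\begin{lemma}\label{l:cell}
For fixed $m$, we have $m^{-3}\E\hat\NN_\square\to\nu_m\mathrm{Id}$, where $\nu_m$ does not depend on the sequence $(u,N)$ or on the position of the box. The matrices of two boxes whose distance tends to infinity are asymptotically independent.
\end{lemma}

\begin{proof}
Consider the $k$th factorial moment measure of the point process of pieces contained in $\square$. Order the $k$ pieces in time. The first starts at a uniform point of the torus. If $j\ge1$ pieces lie between two successive ones, the starting point of the later one has conditional density at most $C(j^{-3/2}+L^{-3})$. So gaps with $K\le j\le KL^2$ contribute $O(K^{-1/2})+o(1)$. Shorter gaps converge by the invariance principle. After a longer gap the position is nearly uniform, up to parity, which does not affect weak limits.

The measure thus converges to a sum over partitions of the $k$ pieces into ordered chains. Different chains are independent. Each starts from Lebesgue measure and consists of unit pieces of one Brownian motion separated by arbitrary integer times. The total mass is at most $C^kk!$, so the point process converges in law. The limit has the symmetries of the cube. For two distant boxes, chains visiting both contribute $o(1)$, so the limits are independent.

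It remains to include the resistances. Fix the number of pieces and their partition into runs of consecutive pieces; this partition is visible in the limit. By the density bound, the law of the runs is at most a constant times the law of independent runs with uniform starting points. By the local limit theorem, this is at most a constant times the law of runs taken in a fixed order from one walk, separated by gaps of $n$ or $n+1$ steps chosen by fair coins.

Under the last law, Theorem~\ref{thm:res}(b) shows that the resistances between starting points converge to a function of the Brownian path. This function depends only on the pieces, since the pieces and resistances are asymptotically independent of the bridges in the gaps. By domination, in every subsequential limit on the torus the resistances are given by the same function.

Finally, write the linear term in the definition of $\NN_\square$ as $2\sum_xd(x)f(x)$. The supremum is infinite unless $d$ sums to zero on each component. In that case it equals $-\frac12\sum d(x)d(y)R_{G_\square}(x,y)$, summed over pairs in a common component. So $\hat\NN_\square$ converges in law, jointly with the pieces, to a bounded function of them.
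\end{proof}

Put $\nu=\liminf_m\nu_m<\infty$. Let $U$ be a box of side $s\to\infty$, or the whole torus with $s=L$. Call a sequence of configurations \emph{typical} if
\begin{itemize}
\item the averages of $\rho_z^{100}$ over $U$ are bounded;
\item for each $m$, the field $m^{-3}\hat\NN_\square$ on a grid of $m$-boxes in $U$, rescaled to the unit cube, converges weakly to $\nu_m\mathrm{Id}$.
\end{itemize}
By Lemmas~\ref{l:local} and~\ref{l:cell} and Skorokhod's theorem, every subsequence has a further subsequence that can be realized as an almost surely typical one.

\begin{proposition}\label{p:inf}
We have $\nu>0$. Along a typical sequence, let $s^{-3}\En_U(f)\to e<\infty$. After subtracting constants and passing to a subsequence, $s^{-1}F(s\,\cdot)$ converges in $L^4$ to some $g$, the discrete gradients converge weakly in $L^{7/4}$, and
\[
\int|\nabla g|^2\le\nu e .
\]
If $U$ is a box, $F$ is restricted to $U^-$.
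\end{proposition}

\begin{proof}
By \eqref{eq:coer} and H\"older's inequality, $\nabla F$ is bounded in $L^{7/4}$. Rellich's theorem gives the convergence.

Let $\psi$ be a smooth vector field. In each regular $m$-box, use the definition of $\NN_\square$ with $\xi$ equal to the local value of $\psi$, and sum over boxes. The graphs $G_\square$ are disjoint. The omitted sites have density $O(m^{-1/2})$, so by H\"older's inequality their contribution vanishes as $m\to\infty$. Letting $m\to\infty$ along a sequence with $\nu_m\to\nu$, we get
\[
2\int\psi\cdot\nabla g\le e+\nu\int|\psi|^2 .
\]
Optimize over $\psi$. By Lemma~\ref{l:local}(b), nonconstant limits $g$ occur with $e<\infty$, so $\nu>0$.
\end{proof}

\begin{proposition}\label{p:sup}
Let $g$ be smooth on the unit torus, $g_L=Lg(\cdot/L)$ and $\epsilon>0$. There are functions $f$ on $\range$ with $|f-g_L|\le C(g,\epsilon)$ and
\[
\limsup\ \E\Big[\Big(L^{-3}\En(f)-\nu^{-1}\int|\nabla g|^2\Big)_+\Big]\le C(g)\sqrt\epsilon .
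\]
The same holds for the multivalued function $g(x)=x_1$, with $f-g_L$ single-valued.
\end{proposition}

\begin{proof}
Call a regular $m$-box \emph{fine} if there are functions $f^1,f^2,f^3$ on $G_\square$ such that
\begin{itemize}
\item $\En_\square(\sum_i\xi_if^i)\le(\nu^{-1}+\epsilon)|\xi|^2m^3$ for all $\xi$;
\item $|f^i-z_i|\le\epsilon m$ on $V_z$ for all but $\epsilon m^3$ sites $z\in\square^-$.
\end{itemize}
We claim that, for all large fixed $m$, each box is eventually fine with probability at least $1-\epsilon$.

Otherwise there is a sequence of counterexamples with $m\to\infty$ and $m^{-3}\E\hat\NN_\square\ge(\nu-o(1))\mathrm{Id}$. We may take it to be typical. Let $f^\xi$ be the maximizer defining $\NN_\square$, chosen linear in $\xi$. Its energy is $\xi\cdot\NN_\square\xi$, which is also half of the linear term. By Proposition~\ref{p:inf}, any subsequential limits $\tilde g$ of the rescaled maximizer and $e$ of its energy satisfy
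\[
e=\int\xi\cdot\nabla\tilde g,\qquad\int|\nabla\tilde g|^2\le\nu e .
\]
So $e\le\nu|\xi|^2$, with equality only if $\nabla\tilde g=\nu\xi$. By uniform integrability and the lower bound on the mean, $m^{-3}\xi\cdot\NN_\square\xi\to\nu|\xi|^2$ in probability. Take $f^i=\nu^{-1}f^{e_i}+\text{const}$, and use \eqref{eq:coer} to control the oscillation on $V_z$. The box is then fine with probability tending to $1$, a contradiction.

Fix a large $m$. Outside the fine boxes of a grid, put $f=\Pi g_L$. In a fine box, take the first-order Taylor polynomial of $g_L$ at its center and replace the coordinates by the $f^i$. Truncate the result to lie between $\Pi g_L-\Pi h$ and $\Pi g_L+\Pi h$, where $h=(\dist(\cdot,\square^c)-2\sqrt m)_+$. This defines $f$ on all of $\range$, and $|f-g_L|\le Cm$.

In a fine box the truncation acts on $O(\epsilon m^3)$ cubes. On an edge where it acts, the increment of $f$ is at most the largest of the increments of the three functions involved. By Lemma~\ref{l:local}(b),
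\[
L^{-3}\En(f)\le(\nu^{-1}+\epsilon)\int|\nabla g|^2+o(1)+CL^{-3}\sum_{z\in\mathcal Z}\rho_z ,
\]
where the set $\mathcal Z$ has expected density $O(\epsilon)$. Apply Cauchy--Schwarz. The construction is local, so it also applies to $g(x)=x_1$.
\end{proof}

\section{Proof of Theorems~\ref{thm:mix} and~\ref{thm:cond}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
\emph{The stationary measure.}
The number of edges created by a step of the walk is a function of the preceding $k$ steps, except with probability $O(k^{-1/2}+u)$. So there is $e_0>0$ such that each complete piece creates $(e_0+o(1))n$ edges, in $L^1$. The starting points of the pieces equidistribute, by the moment computation in Lemma~\ref{l:cell}. Hence the number of edges satisfies $|E|\sim e_0uN^3$, and $\pi$ converges weakly to the uniform law on the unit torus, both in probability. Also $L^3\pi(Q_z)\le C\rho_z$.

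We pass to a subsequence along which these limits hold almost surely and the configurations are typical. We may also assume that the approximations of Proposition~\ref{p:sup} hold almost surely, with $\epsilon\to0$ slowly, for a countable dense set of functions $g$.

\smallskip
\emph{The spectrum.}
Let $\D=L^{-1}\En$. The Dirichlet form of the lazy walk in $L^2(\pi)$ is $\D/\Theta$, where
\[
\Theta=4|E|a_n/L\sim4e_0\kappa_0N^2u^{-\beta}.
\]
Write $\|\cdot\|_r$ for norms with respect to the uniform law on $(\Z/L\Z)^3$. Let $f^*(z)=\max_{V_z}|f|$, and let $\bar F$ be the mean of $F$. Since $\max\rho_z\le CL^{3/100}$, \eqref{eq:coer} gives
\[
\|\osc_{V_z}f\|_4\le L^{3/4}\|\osc_{V_z}f\|_2=o(1)\sqrt{\D(f)} .
\]
Together with the $L^{7/4}$ bound on the gradient and the Sobolev inequality, this yields
\begin{equation}\label{eq:sob}
\|(f-\bar F)^*\|_4^2\le C\D(f).
\end{equation}

By Proposition~\ref{p:inf}, sequences bounded in $\D$ and in $L^2(\pi)$ therefore have subsequential limits $g$. Their inner products converge, and $\liminf\D(f)\ge\nu^{-1}\int|\nabla g|^2$. By Proposition~\ref{p:sup}, this bound is attained. By the parallelogram law, linear combinations of sequences that attain it also attain it. The min-max principle now shows that the eigenvalues $\lambda_i$ of $\D$ converge to those of $-\nu^{-1}\Delta$. Along a subsequence, the normalized eigenfunctions $\varphi_i$ converge to an orthonormal basis of eigenfunctions $g_i$.

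\smallskip
\emph{Uniform convergence of eigenfunctions.}
We use Stampacchia's iteration. Let $\tilde g=\Pi(g_i(\cdot/L))$ and $\psi=\varphi_i-\tilde g$. Let $\alpha(k)$ be the fraction of sites $z$ with $\max_{V_z}\psi>k$. Then $\alpha(k)\to0$ for every $k>0$.

For $w=(\psi-k)_+$, \eqref{eq:sob} gives $\|w^*\|_4^2\le C\D(w)$ once $\alpha(k)\le\frac12$. By H\"older's inequality and Lemma~\ref{l:local}(b),
\[
\D(w)\le\D(\psi,w)=\lambda_i\langle\varphi_i,w\rangle_\pi-\D(\tilde g,w)\le C\alpha(k)^{3/8}\sqrt{\D(w)} .
\]
Hence $\alpha(k')\le C(k'-k)^{-4}\alpha(k)^{3/2}$ for $k'>k$. Iterating gives $\max\psi\le k+C\alpha(k)^{1/8}$. The same applies to $-\psi$, so $\varphi_i-g_i(\cdot/L)\to0$ uniformly on $\range$.

\smallskip
\emph{Conclusion.}
By \eqref{eq:sob}, $\|f-\pi f\|_{L^3(\pi)}^2\le C\D(f)$. By the Nash argument \cite{SC}, $p_{t\Theta}(x,x)/\pi(x)\le C(t)$ for every $t>0$. Used at time $t/2$, this controls the tail of the eigenfunction expansion. So, uniformly in $x$,
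\[
\frac{p_{t\Theta}(x,x)}{\pi(x)}-1\longrightarrow\sum_{k\in\Z^3\setminus\{0\}}e^{-4\pi^2|k|^2t/\nu}.
\]
The lazy walk has nonnegative spectrum, so the maximum in the definition of $\mix$ is attained on the diagonal and is nonincreasing in time. The limit is continuous and strictly decreasing in $t$, and equals $\frac14$ at a unique $t_*$. Hence $\mix/\Theta\to t_*$. This proves the theorem with $\kappa_1=4e_0\kappa_0t_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
In lattice units, the function $\ell f$ has energy $L^{-3}\En(f)/(\ell a_n)$ per site, and $\ell a_n\sim\kappa_0u^{-1-\beta}$. For fixed $u$, the set $\range$ converges locally in law to $\mathcal I^u$ as $N\to\infty$ \cite{Wi}.

For the upper bound, apply Proposition~\ref{p:sup} to $g(x)=x_1$. It holds along every sequence, and hence uniformly for small $u$ and large $uN$. Fix $u$, translate by a uniform vector, and let $N\to\infty$ along a subsequence. The corrector $\ell(f-g_L)$ converges to a bounded field that is jointly stationary with $\mathcal I^u$. Let $\chi$ be its conditional expectation at the origin given $\mathcal I^u$. By Jensen's inequality, $\limsup_{u\to0}\kappa_0u^{-1-\beta}\Sigma(u)\le\nu^{-1}$.

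For the lower bound, choose a bounded local function $\chi$ that attains $\Sigma(u)$ up to $u^{10}$. Take $N=N(u)\ge u^{-2}$ so large that $\sup|\chi|\le uN$, and that $x_1+\chi(\range-x)$ has expected energy at most $\Sigma(u)+2u^{10}$ per site. Apply Proposition~\ref{p:inf} to this function, divided by $\ell$, in a box of side $\lfloor L/2\rfloor$. The limit is $g(x)=x_1$, and Fatou's lemma gives $\liminf_{u\to0}\kappa_0u^{-1-\beta}\Sigma(u)\ge\nu^{-1}$. So the theorem holds with $\kappa_2=1/(\kappa_0\nu)$.
\end{proof}

\begin{remark}
\begin{enumerate}[(a)]
\item The simple random walk on $\mathcal I^u$ satisfies a quenched invariance principle \cite{PRS}. By the usual variational formula, its variance per coordinate is $\Sigma(u)$ divided by the number of edges per site. By Theorem~\ref{thm:cond}, this variance is asymptotic to a constant times $u^\beta$.
\item We do not determine the value of $\beta$ beyond the bounds $2(1-\zeta)\le\beta\le\frac53$. Section~\ref{sec:hom} is qualitative, so it gives no rate of convergence in Theorems~\ref{thm:mix} and~\ref{thm:cond}.
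\end{enumerate}
\end{remark}

\end{document}
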